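\documentclass[12pt]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fJ}{\mathfrak{J}}
\let\ol\overline
\let\ul\underline
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Brk}{Brk}
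\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\bias}{bias}

\title{A local-global principle for arbitrarily many forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_1, \ldots, f_r$ be forms of degree $d$ over a number field $k$. The general theorems that produce many rational points on their zero locus, from that of Birch to that of Bik, Draisma and Snowden, require every linear combination of the $f_i$ to have large strength compared with $r$. We give a criterion that does not involve $r$. Suppose that each $j$-dimensional space of linear combinations contains a form of strength at least $Cj(1+\log j)^4$, where $C$ depends only on $d$ and $k$. Then the smooth locus satisfies the Hasse principle and weak approximation, and over $\bQ$ the Hardy--Littlewood formula holds. The criterion is optimal up to the constant and the logarithm, since strength $j/2$ is needed just for the forms to define a complete intersection. The proof combines Rydin Myerson's repulsion principle with o-minimal geometry.
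\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Results}

Let $k$ be a number field, and let $\ul{f}=(f_1, \ldots, f_r)$ be forms of degree $d \ge 2$ in $n$ variables over $k$. When $k$ is totally imaginary, Bik, Draisma and Snowden \cite{BDS} strengthened Brauer's theorem \cite{Brauer} by showing that the $k$-points of the zero locus are Zariski dense, provided that every non-trivial linear combination of the $f_i$ has sufficiently large strength. For any $k$, the circle method gives the same conclusion if there are smooth points over all completions \cite{Birch, Schmidt, Skinner}. In both cases the strength required of each form grows with $r$. In this paper we remove $r$ from the second statement.

The idea is to measure strength on subspaces of every dimension. We write $\str(f)$ for the strength of a form and $\Brk(f)$ for its Birch rank (see \S\ref{ss:defs}), and we put $a \cdot \ul{f}=\sum a_i f_i$.

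\begin{definition}
For $1 \le j \le r$, the \emph{$j$th strength} and \emph{$j$th Birch rank} of $\ul{f}$ are
\[
\str_j(\ul{f}) = \min_{\substack{U \subset k^r \\ \dim U=j}} \max_{a \in U}\, \str(a \cdot \ul{f}), \qquad
\Brk_j(\ul{f}) = \min_{\substack{U \subset \ol{k}{}^r \\ \dim U=j}} \max_{a \in U}\, \Brk(a \cdot \ul{f}),
\]
where $U$ runs over linear subspaces.
\end{definition}

Thus $\str_1(\ul{f})$ is the usual strength of the tuple. For $b \in k^r$, let $Z_b$ be the affine variety $\ul{f}=b$, and let $Z_b^{\circ}$ be the open subset on which the Jacobian matrix has rank $r$.

\begin{definition}
The tuple $\ul{f}$ satisfies the \emph{local-global principle} if, for every $b \in k^r$, the variety $Z_b$ is geometrically irreducible of codimension $r$, and $Z_b^{\circ}(k)$ is dense in the product $\prod_v Z_b^{\circ}(k_v)$ over all places of $k$.
\end{definition}

This includes the Hasse principle and weak approximation for $Z_b^{\circ}$. It implies that $Z_b(k)$ is Zariski dense in $Z_b$ if $Z_b^{\circ}$ has points over all completions, and in particular if $Z_b^{\circ}$ has one $k$-point. Here is our first main result.

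\begin{theorem} \label{thm:str}
There is a constant $C_1=C_1(d,k)$ such that $\ul{f}$ satisfies the local-global principle whenever
\[
\str_j(\ul{f}) \ge C_1\, j (1+\log j)^4 \qquad \text{for all } 1 \le j \le r.
\]
\end{theorem}

The hypothesis allows arbitrarily many equations, each of bounded strength. It cannot be weakened much: any tuple for which $Z_0$ has codimension $r$ satisfies $\str_j(\ul{f}) \ge j/2$ and $\Brk_j(\ul{f}) \ge j$ (Proposition~\ref{prop:necessary}). We deduce Theorem~\ref{thm:str} from the following geometric criterion.

\begin{theorem} \label{thm:brk}
The tuple $\ul{f}$ satisfies the local-global principle whenever
\begin{equation} \label{eq:harmonic}
\sum_{j=1}^r \frac{1}{\Brk_j(\ul{f})} \le \frac{1}{2^{d+15} d^3\, [k:\bQ]}.
\end{equation}
\end{theorem}

When $k=\bQ$, either hypothesis also gives the Hardy--Littlewood formula for the number of integer solutions, with a power saving (Theorem~\ref{thm:count}).

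As an illustration, we treat sparse systems, in which each equation involves only $O(\log r)$ variables.

\begin{corollary}
Let $h \ge 2^{d+15} d^3 [k:\bQ](1+\log r)$ be an integer. Let $I_1, \ldots, I_r$ be sets of variables such that, for each $j$, the union of any $j$ of them has at least $hj$ elements. Then a Zariski general tuple in which $f_i$ involves only the variables in $I_i$ satisfies the local-global principle.
\end{corollary}

\begin{proof}
By Hall's marriage theorem there are disjoint subsets $I_i' \subset I_i$ of size $h$. A $j$-dimensional subspace of $\ol{k}{}^r$ contains a vector with at least $j$ nonzero coordinates, so the forms $\sum_{x \in I_i'} x^d$ have $\Brk_j \ge hj$ for all $j$. These inequalities define an open set of tuples, by Proposition~\ref{prop:basic}(c) and the properness of the Grassmannian. They imply \eqref{eq:harmonic}.
\end{proof}

\subsection{Idea of proof}

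We first describe an algebraic model. Let $Y$ be the variety of those $a$ with $\Brk(a \cdot \ul{f}) \le \sigma$. A tangent vector at a smooth point of $Y$ is a limit of multiples of differences of points of $Y$, so it has rank at most $2\sigma$. Since the tangent space is linear, $\dim Y$ is at most the number of $j$ with $\Brk_j(\ul{f}) \le 2\sigma$. Thus \eqref{eq:harmonic} permits forms of low rank, but makes them rare.

The circle method needs an arithmetic version of this statement. Let $E$ be the set of $\alpha \in [0,1]^r$ at which the exponential sum of $\alpha \cdot \ul{f}$ over a box of side $P$ is at least $P^{n-\rho}$. We must show that $E$ has small measure. Rydin Myerson \cite{RM1} observed that the difference of two nearby points of $E$ behaves like a real form of low rank. He assumes that no such forms exist, and concludes that the points of $E$ repel each other.

In our setting they do not. Instead, we show that their normalized differences lie in a set definable in an o-minimal structure. Such a set has a $C^2$ parametrization of bounded complexity, which lets us run the tangent space argument quantitatively. The outcome is that, at the scale $P^{-t}$, the set $E$ has dimension at most the number of $j$ with
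\[
\Brk_j(\ul{f}) \ll \rho/\min(t,d-t).
\]
We then integrate this bound over $0<t<d$. The index $j$ contributes $O(\rho/\Brk_j(\ul{f}))$, and this is the origin of the sum in \eqref{eq:harmonic}.

\subsection{Motivation}

Thresholds that grow with $r$ are the reason that regularization is so expensive in \cite{BDS}: each decomposition adds equations, and so raises the threshold for all the others. This led us to ask how much strength a large system really needs. Theorem~\ref{thm:str} and Proposition~\ref{prop:necessary} answer this, up to the constant and the logarithm, for the passage from local to global points.

Our results stop short of a nearly linear form of Brauer's theorem itself. They concern forms of a single degree, and they do not produce the local points. We also do not know if the logarithm can be removed.

\subsection{Related work}

Lampert \cite{Lampert} and Lampert, Snowden and Ziegler \cite{LSZ} made the density theorems effective, with bounds polynomial in $r$.

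In the circle method, Birch \cite{Birch} and Schmidt \cite{Schmidt} need rank of order $r^2$. Dietmann \cite{Dietmann} and Schindler \cite{Schindler} showed that in Birch's criterion it is enough to consider rational combinations. The work closest to ours is that of Rydin Myerson \cite{RM1, RM2, RM3}, which builds on ideas of Bentkus--G\"otze and M\"uller. He obtains conditions linear in $r$ for quadratic forms, for smooth intersections of cubics, and for Zariski general systems of higher degree. Recently, Kim and Yeon \cite{KY} treated smooth intersections of quadrics in $4r+1$ variables, and repulsion was applied to semistable systems of cubics in \cite{Cubic}. Theorem~\ref{thm:brk} contains the criterion $\Brk_1(\ul{f}) \gg_{d,k} r$ as a special case, though with a worse constant than in \cite{RM1, RM2, RM3, KY}.

Conditions that are uniform in $r$ were known for special systems, such as restrictions of scalars \cite{Skinner} and diagonal systems \cite{BC}. No logarithm is needed in those cases.

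\subsection{Outline}

In \S\ref{s:rank} we compare the hypotheses of the two theorems. In \S\ref{s:red} we derive both theorems from a measure estimate, Proposition~\ref{prop:key}. The proof of that estimate occupies \S\ref{s:real} (real geometry) and \S\ref{s:int} (exponential sums).

\subsection{Notation and conventions}

We write $e(t)=e^{2\pi i t}$, $|\cdot|$ for the Euclidean norm, $|\cdot|_\infty$ for the sup norm, and $\|\cdot\|$ for the sup distance to the nearest integer vector. Boxes and cubes have sides parallel to the axes. Implied constants may depend on $\ul{f}$ and on any parameter declared to be fixed. We set $1/0=\infty$.

\section{Background on strength and Birch rank} \label{s:rank}

\subsection{Basic definitions} \label{ss:defs}

Let $f$ be a form of degree $d$ over $k$. Its \emph{strength} is the least $s$ such that $f=g_1h_1+\cdots+g_sh_s$ for forms $g_i$, $h_i$ over $k$ of degree less than $d$. Its \emph{Birch rank} is the codimension of the cone $\nabla f=0$ in affine $n$-space.

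\begin{proposition} \label{prop:basic}
The following hold for forms of degree $d$ in characteristic $0$.
\begin{enumerate}[(a)]
\item $\Brk(f) \le 2\str(f)$.
\item $\Brk(f+g) \le \Brk(f)+\Brk(g)$, with equality if $f$ and $g$ share no variables.
\item For each $\sigma$, the condition $\Brk(f) \le \sigma$ is Zariski closed.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), the gradient vanishes wherever all $g_i$ and $h_i$ do. For (b), the codimension of an intersection of cones is at most the sum of their codimensions, and for disjoint variables the cone attached to $f+g$ is a product. Part (c) is the upper semicontinuity of dimension in a family of cones.
\end{proof}

Part (a) has a converse.

\begin{theorem}[Baily--Lampert \cite{BL}] \label{thm:BL}
There is a constant $C_2=C_2(d,k)$ such that $\str(f) \le C_2 \Brk(f)$ for every form $f$ of degree $d$ over $k$.
\end{theorem}

For a subspace $U \subset \ol{k}{}^r$, put $\Brk(U)=\max_{a \in U} \Brk(a \cdot \ul{f})$. By Proposition~\ref{prop:basic}, the maximum is attained on a dense open subset of $U$, and $\Brk(U+U') \le \Brk(U)+\Brk(U')$. The numbers $\Brk_j(\ul{f})$ are non-decreasing in $j$. They are unchanged if we replace $\ol{k}$ by a larger algebraically closed field. We write
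\[
J(\sigma) = \# \{ j : \Brk_j(\ul{f}) \le \sigma \}.
\]
This is the largest dimension of a subspace $U$ with $\Brk(U) \le \sigma$.

\subsection{Complete intersections}

The next proposition shows that our hypotheses are nearly necessary.

\begin{proposition} \label{prop:necessary}
If $Z_0$ has codimension $r$, then $\Brk_j(\ul{f}) \ge j$ and $\str_j(\ul{f}) \ge j/2$ for all $j$.
\end{proposition}

\begin{proof}
The $f_i$ form a regular sequence, so the linear system given by a $j$-dimensional subspace has base locus of codimension $j$. By Bertini's theorem and Euler's identity, the gradient of a general member vanishes only on the base locus. That member therefore has Birch rank at least $j$. If the subspace is defined over $k$, choose the member over $k$ and apply Proposition~\ref{prop:basic}(a).
\end{proof}

\subsection{Passing to the algebraic closure}

Theorem~\ref{thm:str} concerns subspaces defined over $k$, while Theorem~\ref{thm:brk} concerns all subspaces. We bridge the gap by an argument of Harder--Narasimhan type. Put $\ell(j)=1+\log j$.

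\begin{proposition} \label{prop:descent}
Let $H>0$. Suppose that $\Brk(W) \ge H w\, \ell(w)^4$ for every subspace $W$ of dimension $w \ge 1$ that is defined over $k$. Then $\sum_j 1/\Brk_j(\ul{f}) \le 8/H$.
\end{proposition}

\begin{proof}
Put $c_i=H i\, \ell(i)^3$. We first show that, for $\sigma \ge 0$,
\begin{equation} \label{eq:J}
J(\sigma) \le \sum_{i \ge 1} \min(1, \sigma/c_i).
\end{equation}
Choose $U$ of dimension $J(\sigma)$ with $\Brk(U) \le \sigma$, and let $U_1, \ldots, U_m$ be its Galois conjugates. For $0 \le \lambda \le 1$ and a subspace $W \subset \ol{k}{}^r$, put
\[
\phi_\lambda(W)=\frac{1}{m} \sum_{i=1}^m \dim(W \cap U_i) - \lambda \dim W.
\]
We have $\phi_\lambda(W+W')+\phi_\lambda(W \cap W') \ge \phi_\lambda(W)+\phi_\lambda(W')$. Hence $\phi_\lambda$ has a unique largest maximizer $W_\lambda$. It is Galois stable, and so defined over $k$. Let $w(\lambda)$ be its dimension. The function $\max \phi_\lambda$ is continuous and piecewise linear in $\lambda$, with slope $-w(\lambda)$. It equals $\dim U$ at $0$ and vanishes at $1$. Thus
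\[
J(\sigma)=\int_0^1 w(\lambda)\, d\lambda.
\]

Suppose that $0<\lambda<1$ and $w=w(\lambda) \ge 1$. For a subspace $W' \subset W_\lambda$ we have $\phi_\lambda(W') \le \phi_\lambda(W_\lambda)$, so there is an $i$ with
\[
\dim(W_\lambda \cap U_i)-\dim(W' \cap U_i) \ge \lambda (w-\dim W').
\]
Adding $W_\lambda \cap U_i$ to $W'$ therefore multiplies the codimension in $W_\lambda$ by at most $1-\lambda$. Starting from $W'=0$, we reach $W_\lambda$ in at most $1+\lambda^{-1}\log w \le \ell(w)/\lambda$ steps. Hence
\[
Hw\,\ell(w)^4 \le \Brk(W_\lambda) \le \sigma \ell(w)/\lambda.
\]
It follows that $w(\lambda) \ge i$ forces $\lambda \le \sigma/c_i$, which proves \eqref{eq:J}.

Since $\sum_i 1/c_i \le 3/(2H)$, we have $J(\sigma)=0$ for $\sigma \le H/2$. Therefore
\[
\sum_j \frac{1}{\Brk_j(\ul{f})} = \int_{H/2}^\infty \frac{J(\sigma)}{\sigma^2}\, d\sigma
\le \sum_{i \ge 1} \frac{1+\log(2c_i/H)}{c_i} \le \frac{4}{H} \sum_{i \ge 1} \frac{1}{i\, \ell(i)^2} \le \frac{8}{H}. \qedhere
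\]
\end{proof}

\section{Reduction to Proposition~\ref{prop:key}} \label{s:red}

\subsection{Set-up} \label{ss:setup}

Except in \S\ref{ss:pf-brk} and \S\ref{ss:pf-str}, we assume from now on that $k=\bQ$, that the $f_i$ have integer coefficients, and that \eqref{eq:harmonic} holds. In particular, the $f_i$ are linearly independent. Fix a box $\cB \subset \bR^n$ with non-empty interior and sides at most $1$, an integer $M \ge 1$, and a vector $x_0 \in \bZ^n$. For real $P \ge 2$ and $\alpha \in \bR^r$, put
\[
S(\alpha)=\sum_{\substack{x \in P\cB \cap \bZ^n \\ x \equiv x_0 \bmod M}} e(\alpha \cdot \ul{f}(x)).
\]
Everything rests on the following estimate, which we prove in \S\ref{s:real} and \S\ref{s:int}.

\begin{proposition} \label{prop:key}
For each fixed $\rho>0$, the set of $\alpha \in [0,1]^r$ with $|S(\alpha)| \ge P^{n-\rho}$ has measure $O(P^{-dr+\rho/2})$.
\end{proposition}

\subsection{Weyl's inequality} \label{ss:weyl}

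Put $N=(d-1)n$. For a real form $f$ of degree $d$, and $x=(x_1, \ldots, x_{d-1})$ in $(\bR^n)^{d-1}=\bR^N$, put
\[
m_f(x)=\partial_{x_1} \cdots \partial_{x_{d-1}} \nabla f \in \bR^n.
\]
This is linear in $f$ and in each $x_i$, and $m_f(v, \ldots, v)=(d-1)!\, \nabla f(v)$. We abbreviate $m_{\beta \cdot \ul{f}}$ to $m_\beta$. Weyl differencing and Davenport's shrinking lemma give the following; see \cite[\S 2]{Birch} or \cite[\S 3.1]{RM1}.

\begin{lemma} \label{lem:weyl}
Let $p$ be a real polynomial of degree at most $d$ in $n$ variables, with degree $d$ part $f$. Let $\cB'$ be a box with sides at most $P$, and let $1 \le X \le P$ and $\eta>0$. Then
\[
\Big| P^{-n} \sum_{v \in \cB' \cap \bZ^n} e(p(v)) \Big|^{2^{d-1}} \ll P^\eta X^{-N} \# \{ x \in \bZ^N : |x|_\infty \le X,\ \|m_f(x)\| \le X^{d-1}P^{-d} \},
\]
with an implied constant depending only on $n$, $d$ and $\eta$.
\end{lemma}

The substitution $x=x_0+Mv$ turns $S(\alpha)$ into such a sum, with leading form $\alpha \cdot M^d\ul{f}$. The tuple $M^d \ul{f}$ has the same Birch ranks as $\ul{f}$, so we suppress the factor $M^d$ when applying the lemma.

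\subsection{Minor arcs}

For $\Delta>0$, let $\fM(\Delta) \subset \bR^r/\bZ^r$ be the set of points $a/q+P^{-d}\gamma$ with $1 \le q \le P^\Delta$, $a \in \bZ^r$, $\gcd(a,q)=1$ and $|\gamma|_\infty \le P^\Delta$.

\begin{proposition} \label{prop:minor}
For each fixed $0<\Delta<1$ there is a $\delta>0$ such that the integral of $|S|$ over the complement of $\fM(\Delta)$ is $O(P^{n-dr-\delta})$.
\end{proposition}

\begin{proof}
Put $\theta=\Delta/(dr)$, $X=P^\theta$ and $\rho_0=\theta/2^{d+1}$. Following \cite{Dietmann, Schindler}, we first show that $|S(\alpha)| \ge P^{n-\rho_0}$ implies $\alpha \in \fM(\Delta)$ when $P$ is large. Lemma~\ref{lem:weyl} gives $\gg X^{N-1/2}$ integer points $x$ with $|x|_\infty \le X$ and $\|m_\alpha(x)\| \le X^{d-1}P^{-d}$. Each coordinate of $m_\alpha(x)$ has the form $\alpha \cdot u$, where $u \in \bZ^r$ depends on $x$ and has size $O(X^{d-1})$. These vectors $u$ span $\bQ^r$. Indeed, otherwise $m_a$ would vanish at all of our points for some $a \ne 0$, whereas a nonzero polynomial of degree $d-1$ vanishes at only $O(X^{N-1})$ of them. Cramer's rule, applied to $r$ independent vectors $u$, gives $q \ge 1$ and $a \in \bZ^r$ with $q \ll X^{(d-1)r}$ and $|q\alpha-a| \ll X^{(d-1)r}P^{-d}$. So $\alpha \in \fM(\Delta)$.

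Now put $\rho_i=(3/2)^i \rho_0$. By Proposition~\ref{prop:key}, the set on which $P^{n-\rho_{i+1}} \le |S| < P^{n-\rho_i}$ contributes $O(P^{n-dr-\rho_i/4})$. We stop at the first $i$ with $\rho_i>dr+1$, and bound the rest trivially.
\end{proof}

\subsection{The asymptotic formula}

Put
\[
S_q(a)=q^{-n} \sum_{v \bmod q} e\big(a \cdot \ul{f}(x_0+Mv)/q\big), \qquad I(\gamma)=\int_{\cB} e(\gamma \cdot \ul{f}(x))\, dx,
\]
and
\[
\fS(b)=\sum_{q \ge 1} \sum_a S_q(a) e(-a \cdot b/q), \qquad \fJ(b)=\int_{\bR^r} I(\gamma) e(-\gamma \cdot b)\, d\gamma.
\]
Here and below, $a$ runs over the vectors modulo $q$ with $\gcd(a,q)=1$.

\begin{theorem} \label{thm:count}
Both $\fS$ and $\fJ$ converge absolutely. There is a $\delta>0$ such that, uniformly for $b \in \bZ^r$, the number of $x \in P\cB \cap \bZ^n$ with $x \equiv x_0 \bmod M$ and $\ul{f}(x)=b$ is
\[
M^{-n}\, \fS(b)\, \fJ(P^{-d}b)\, P^{n-dr}+O(P^{n-dr-\delta}).
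\]
\end{theorem}

\begin{proof}
Put $\Delta=1/(4r+6)$ and $Q=P^\Delta$. For large $P$, the arcs making up $\fM(\Delta)$ are disjoint, and their total measure is $O(Q^{2r+1}P^{-dr})$. Splitting into residue classes and comparing with the integral, we find that on these arcs
\begin{equation} \label{eq:major}
S(a/q+P^{-d}\gamma)=(P/M)^n S_q(a) I(\gamma)+O(Q^2P^{n-1}).
\end{equation}
The error term integrates to $O(P^{n-dr-1/2})$.

Take absolute values in \eqref{eq:major}, integrate over $\fM(\Delta) \setminus \fM(\Delta/2)$, and apply Proposition~\ref{prop:minor} with $\Delta/2$. This shows that the part of
\[
\sum_{q} \sum_a \int |S_q(a) I(\gamma)|\, d\gamma
\]
with $Q^{1/2}<\max(q,|\gamma|_\infty) \le Q$ is $O(Q^{-\delta'})$ for some $\delta'>0$. This holds for all large $Q$. Applying it to $Q^2, Q^4, \ldots$, we see that the whole expression converges, and that the part with $\max(q,|\gamma|_\infty)>Q$ is $O(Q^{-\delta'})$. The expression is the product of $\sum |S_q(a)|$ and $\int |I|$, both of which are positive, so both are finite.

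The number of solutions is $\int_{[0,1]^r} S(\alpha)e(-\alpha \cdot b)\, d\alpha$. The formula now follows from Proposition~\ref{prop:minor}, \eqref{eq:major} and the bound for the tail.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:brk}} \label{ss:pf-brk}

We first reduce to $k=\bQ$. Let $D=[k:\bQ]$, and let $\ul{g}$ be the tuple of $Dr$ rational forms obtained by restriction of scalars. Over $\ol{\bQ}$, it is equivalent to the $D$ conjugates of $\ul{f}$, placed in disjoint sets of variables. A $j$-dimensional subspace of $(\ol{\bQ}{}^r)^D$ has image of dimension at least $j/D$ in one of the factors. So $\Brk_j(\ul{g}) \ge \Brk_{\lceil j/D \rceil}(\ul{f})$ by Proposition~\ref{prop:basic}(b), and $\ul{g}$ satisfies \eqref{eq:harmonic} over $\bQ$. The local-global principle for $\ul{g}$ implies it for $\ul{f}$. After clearing denominators, we are in the setting of \S\ref{ss:setup}.

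By absolute convergence and Fourier inversion, $\fJ$ is the continuous density of the image under $\ul{f}$ of Lebesgue measure on $\cB$. Likewise $\fS=\prod_p \sigma_p$, where $\sigma_p$ is the continuous density of the image of the uniform probability measure on $x_0+M\bZ_p^n$. By the implicit function theorem, $\fJ(b)>0$ if $Z_b^\circ(\bR)$ meets the interior of $\cB$, and $\sigma_p(b)>0$ if $Z_b^\circ(\bQ_p)$ meets $x_0+M\bZ_p^n$. Let
\[
\eps_p=\sum_{i \ge 1} \sum_a |S_{p^i}(a)|,
\]
computed with $M=1$. Then $\sum_p \eps_p<\infty$, and $|\sigma_p-1| \le \eps_p$ whenever $p \nmid M$.

Let $b \in \bQ^r$. Scaling the variables, we may assume that $b \in \bZ^r$. We have $\#Z_b(\bF_p)=(1+O(\eps_p))p^{n-r}$. Let $p$ tend to infinity through the primes that split completely in a field of definition for the geometric components of $Z_b$. The Lang--Weil estimate shows that exactly one component has dimension $n-r$ and that none has larger dimension. None has smaller dimension, as there are only $r$ equations. So $Z_b$ is geometrically irreducible of codimension $r$.

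Now let points $x_v \in Z_b^\circ(\bQ_v)$ be given for all $v$. We must approximate them at the real place and at a finite set $\Sigma$ of primes. Enlarge $\Sigma$ so that $\eps_p<1/2$ for $p \notin \Sigma$. Scaling again, assume that $x_p \in \bZ_p^n$ for $p \in \Sigma$. Let $M$ be a high power of the product of the primes in $\Sigma$, choose $x_0$ with $x_p \in x_0+M\bZ_p^n$ for $p \in \Sigma$, and let $\cB$ be a small box centered at $x_\infty$.

Let $P \equiv 1 \bmod M$ be a large integer. For $p \in \Sigma$, multiplication by $P$ preserves $x_0+M\bZ_p^n$ and its measure, so $\sigma_p(P^db)=\sigma_p(b)>0$. Hence $\fS(P^db)$ has a positive lower bound independent of $P$. As $\fJ(b)>0$, Theorem~\ref{thm:count} gives $x \in P\cB$ with $x \equiv x_0 \bmod M$ and $\ul{f}(x)=P^db$. The point $x/P$ is the required approximation. It lies in $Z_b^\circ$ because it is close to $x_\infty$. \qed

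\subsection{Proof of Theorem~\ref{thm:str}} \label{ss:pf-str}

Put $H=2^{d+18}d^3[k:\bQ]$ and $C_1=C_2H$. By Theorem~\ref{thm:BL}, the hypothesis of Proposition~\ref{prop:descent} holds. That proposition gives \eqref{eq:harmonic}, and Theorem~\ref{thm:brk} applies. \qed

\section{Proof of Proposition~\ref{prop:key}: real geometry} \label{s:real}

\subsection{Overview}

For a real form $f$ of degree $d$ and $\delta>0$, put
\[
A(f,\delta)=\{ x \in [-1,1]^N : |m_f(x)| \le \delta \}.
\]
For $0<\eps \le 1$ and $\kappa>0$, put
\[
Y(\eps,\kappa)=\{ \beta \in [-1,1]^r : \vol A(\beta \cdot \ul{f}, \eps^4) \ge \eps^\kappa \}.
\]
This set plays the role of the variety of forms of low rank. The goal of this section is to bound its size.

\begin{proposition} \label{prop:cover}
The set $Y(\eps,\kappa)$ can be covered by $O(\eps^{-J(256d^2\kappa)})$ cubes of side $\eps$, uniformly in $\eps$ and $\kappa$.
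\end{proposition}

We need analytic versions of two properties of rank, semicontinuity and subadditivity. Throughout the section, $c=1/(64d^2)$.

\subsection{Sublevel sets}

The first property is proved with the determinant method of Bombieri and Pila \cite{BP}.

\begin{lemma} \label{lem:sublevel}
Let $f_0$ be a real form of degree $d$ with Birch rank at least $g \ge 1$. Then $\vol A(f,\delta) \ll \delta^{cg}$, uniformly for $0<\delta \le 1$ and for $f$ in a neighborhood of $f_0$.
\end{lemma}

\begin{proof}
Choose a real $g$-dimensional subspace of $\bR^n$ whose complexification meets $\nabla f_0=0$ only at the origin. Embedding it diagonally gives a linear map $\iota \colon \bR^g \to \bR^N$ such that $m_{f_0} \circ \iota$ has no nonzero complex zero. The same is true of $\pi \circ m_{f_0} \circ \iota$ for a general linear map $\pi \colon \bR^n \to \bR^g$.

Let $X \ge 1$ be an integer. For $y \in \bR^N$, put
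\[
\Gamma_y=\{ t \in X^{-1}\bZ^g \cap [-1,1]^g : y+\iota(t) \in A(f,\delta) \}.
\]
This set is empty unless $y$ lies in a fixed bounded region, and
\[
\int \#\Gamma_y\, dy=(2X+1)^g \vol A(f,\delta).
\]
Let $h=\lceil g/2 \rceil$. We claim that $\#\Gamma_y \ll X^{h-1}$ if $\delta X^{32d^2}$ is sufficiently small. Granting this, take $X \asymp \delta^{-1/(32d^2)}$. We get $\vol A(f,\delta) \ll X^{-g/2} \ll \delta^{cg}$ for small $\delta$, which proves the lemma.

Put $m=16d^2h$ and $s=\binom{m+h}{h}$, so that $s \ge (m/h)^h \ge (4d)^g$. Fix a monomial order. The standard monomials of the ideal of $\Gamma_y$ form a basis for the functions on $\Gamma_y$. They are closed under division, and their exponents are at most $2X$. Only $O(X^{h-1})$ such monomials have fewer than $h$ exponents that are at least $m$. So if the claimed bound fails, then there are $h$ variables in which all $s$ monomials of degree at most $m$ are standard. Evaluating these monomials at $s$ suitable points of $\Gamma_y$ gives a nonzero determinant $\Theta$ with entries in $X^{-m}\bZ$. Thus $|\Theta| \ge X^{-ms}$.

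For an upper bound, let $p_1, \ldots, p_g$ be the components of $t \mapsto \pi(m_f(y+\iota(t)))$. They are $O(\delta)$ on $\Gamma_y$. Their parts of degree $d-1$ do not depend on $y$, and for $f=f_0$ these parts form a regular sequence. The polynomial ring is free over the subring generated by this regular sequence, with a basis of $(d-1)^g$ homogeneous elements $\mu$. Consider the products
\[
\mu\, p_1^{b_1} \cdots p_g^{b_g}, \qquad \deg \mu+(d-1)(b_1+\cdots+b_g) \le m.
\]
Their matrix of coefficients is bounded and block triangular by degree. The diagonal blocks depend only on $f$, do so continuously, and are invertible at $f_0$. So for $f$ near $f_0$, every monomial of degree at most $m$ is a combination of these products with bounded coefficients.

At most $(d-1)^g \binom{2g-1}{g} \le s/2$ of the products have $b_1+\cdots+b_g<g$. These are $O(1)$ on $\Gamma_y$, and the others are $O(\delta^g)$. When we expand $\Theta$ multilinearly, each nonzero term involves $s$ distinct products. Hence $\Theta \ll \delta^{gs/2}$. Comparing the two bounds gives $\delta \gg X^{-2m/g} \ge X^{-32d^2}$, which proves the claim.
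\end{proof}

\subsection{Gaussian bias}

For a real form $f$ of degree $d$, put
\[
\bias(f)=\bE \exp(-|m_f(x)|^2/2)=\bE \exp(i\, m_f(x) \cdot x_d),
\]
where $x=(x_1, \ldots, x_{d-1})$ and $x_1, \ldots, x_d$ are independent standard Gaussian vectors in $\bR^n$. The next lemma is a Gaussian version of Lovett's subadditivity of analytic rank \cite{Lovett}, with the same proof.

\begin{lemma} \label{lem:subadd}
We have $\bias(f)\bias(f') \le \bias(2^{-d/2}(f-f'))$.
\end{lemma}

\begin{proof}
Let $L$ be a linear map and $z$ a vector. For standard Gaussian vectors $u$ and $w$, we have
\begin{equation} \label{eq:shift}
\bE_u\, e^{-|Lu+z|^2/2}=\bE_w\, e^{i w \cdot z} e^{-|L^{\mathsf{T}} w|^2/2} \le \bE_u\, e^{-|Lu|^2/2}.
\end{equation}
The product in the lemma is $\bE \exp(i\, m_f(x) \cdot x_d-i\, m_{f'}(y) \cdot y_d)$. Substitute $x_j=(u_j+v_j)/\sqrt{2}$ and $y_j=(u_j-v_j)/\sqrt{2}$, so that the $u_j$ and $v_j$ are again independent standard Gaussians. Fix the $v_j$ and average over $u_d$. The result has absolute value $\exp(-|\Phi(u_1, \ldots, u_{d-1})|^2/2)$, where $\Phi$ is affine in each argument and has multilinear part $2^{-d/2}m_{f-f'}$. Applying \eqref{eq:shift} to $u_1, \ldots, u_{d-1}$ in turn removes the other terms of $\Phi$.
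\end{proof}

\begin{lemma} \label{lem:direction}
Every $j$-dimensional subspace $U \subset \bR^r$ contains a unit vector $\beta$ such that
\[
\bias(\lambda \beta \cdot \ul{f}) \ll \lambda^{-c\Brk_j(\ul{f})} \qquad \text{for all } \lambda>0,
\]
with an implied constant independent of $U$.
\end{lemma}

\begin{proof}
Put $g=\Brk_j(\ul{f})$. The Grassmannian is compact, so it suffices to treat those $U$ near a given $U_0$. As $U_0$ is Zariski dense in its complexification, it contains a unit vector $\beta_0$ with $\Brk(\beta_0 \cdot \ul{f}) \ge g$. Each nearby $U$ contains a unit vector $\beta$ near $\beta_0$, and Lemma~\ref{lem:sublevel} applies to $f=\beta \cdot \ul{f}$.

By homogeneity, for $T \ge 1$ the set of $x \in [-T,T]^N$ with $|m_f(x)| \le \delta$ has volume $O(T^N\delta^{cg})$. Summing over dyadic $T$, we see that the Gaussian probability of $|m_f(x)| \le \delta$ is $O(\delta^{cg})$. This bound is trivially true for $\delta>1$ as well. Hence
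\[
\bias(\lambda f) \ll \int_0^\infty (t/\lambda)^{cg}\, t e^{-t^2/2}\, dt \ll \lambda^{-cg}. \qedhere
\]
\end{proof}

\subsection{Definable sets}

By \emph{definable} we mean definable in the o-minimal structure $\bR_{\mathrm{an},\exp}$ \cite{DM}. We use the following facts.
\begin{enumerate}[(i)]
\item The volume of a member of a bounded semialgebraic family is a definable function of the parameters \cite{CLR}.
\item The members of a definable family have a bounded number of connected components, and definable maps have definable sections over their images, uniformly in families \cite[Ch.~3 and~6]{vdD}.
\item Each non-empty member $Y$ of a definable family of subsets of $[-1,1]^r$ is the union of the images of $O(1)$ maps $(0,1)^{\dim Y} \to Y$ of class $C^2$, whose derivatives of order at most $2$ are $O(1)$. The constants depend only on the family. This is the Yomdin--Gromov theorem, as extended by Pila and Wilkie \cite[\S 5]{PW}.
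\end{enumerate}
For $I \subset \{1, \ldots, r\}$, let $\pi_I \colon \bR^r \to \bR^I$ be the coordinate projection. We give the point $\bR^{\emptyset}$ volume $1$. The following bound goes back to Vitushkin; see \cite{YC}.

\begin{lemma} \label{lem:grid}
A member $Y$ of a definable family of subsets of $[-1,1]^r$ can be covered by $O\big(\sum_I \eps^{-|I|} \vol \pi_I(Y)\big)$ cubes of side $\eps$, uniformly in the family.
\end{lemma}

\begin{proof}
By averaging, we can translate the grid $\eps\bZ^r$ so that the total number of projected grid points in the sets $\pi_I(Y)$ is at most $\sum_I \eps^{-|I|} \vol \pi_I(Y)$. Given a closed grid cube that meets $Y$, choose a face $F$ of least dimension that meets $Y$. The affine span $L$ of $F$ is the fiber of some $\pi_I$ over one of the points just counted. Since $Y$ misses the boundary of $F$, the relative interior of $F$ contains a connected component of $Y \cap L$. By (ii), each $L$ accounts for $O(1)$ faces, and so for $O(1)$ cubes.
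\end{proof}

\subsection{Proof of Proposition~\ref{prop:cover}}

Write $Y=Y(\eps,\kappa)$ and $J=J(256d^2\kappa)$. By (i), the sets $Y$ belong to one definable family. We may assume that $J<r$ and that $\eps$ is small, as otherwise the bound is trivial. Put $g=\Brk_{J+1}(\ul{f})$, so that $g>4\kappa/c$.

Let $\phi \colon (0,1)^l \to Y$ be a $C^2$ map whose derivatives of order at most $2$ are $O(1)$. We claim that, at each point $t$, the differential $d\phi_t$ has at most $J$ singular values exceeding $\eps$.

Suppose not. Then there is a subspace $U \subset \bR^r$ of dimension $J+1$ whose unit vectors all have preimages under $d\phi_t$ of length at most $1/\eps$. Choose a unit vector $\beta \in U$ as in Lemma~\ref{lem:direction}, and write $\eps^3\beta=d\phi_t(u)$ with $|u| \le \eps^2$. We can write $u=u'-u''$, with $|u'|, |u''| \le \eps^2$ and with $t+u'$ and $t+u''$ in $(0,1)^l$: in each coordinate, move only towards the farther endpoint. Taylor's theorem gives
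\[
\eps^3\beta=\phi(t+u')-\phi(t+u'')+O(\eps^4).
\]
So $\eps^3\beta=\beta'-\beta''$, where $\beta'$ and $\beta''$ lie within $O(\eps^4)$ of $Y$.

By the definition of $Y$, we have $m_{\beta'} \ll \eps^4$ on a subset of $[-1,1]^N$ of volume at least $\eps^\kappa$. Thus $\bias(\eps^{-4}\beta' \cdot \ul{f}) \gg \eps^\kappa$, and similarly for $\beta''$. Lemmas~\ref{lem:subadd} and~\ref{lem:direction} now give
\[
\eps^{2\kappa} \ll \bias(2^{-d/2}\eps^{-1}\beta \cdot \ul{f}) \ll \eps^{cg}.
\]
Since $2\kappa<cg/2$ and $g \ge 1$, we obtain $1 \ll \eps^{c/2}$. The constant is independent of $\eps$ and $\kappa$, so this fails for small $\eps$. The claim follows.

For each $I$, use (ii) to choose a definable subset $Y_I \subset Y$ that $\pi_I$ maps bijectively onto $\pi_I(Y)$. It has dimension at most $|I|$. Parametrize it as in (iii). If $\dim Y_I<|I|$, then $\pi_I(Y)$ has volume $0$. Otherwise, for each map $\phi$ in the parametrization, the Jacobian determinant of $\pi_I \circ \phi$ is bounded by the product of the singular values of $d\phi$. By the claim,
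\[
\vol \pi_I(Y) \ll \eps^{\max(0,|I|-J)}.
\]
The proposition now follows from Lemma~\ref{lem:grid}. \qed

\section{Proof of Proposition~\ref{prop:key}: exponential sums} \label{s:int}

\subsection{Overview}

Fix $\rho>0$, and let $E$ be the set of $\alpha \in [0,1]^r$ with $|S(\alpha)| \ge P^{n-\rho}$. We cover $E$ by cubes of side $P^{-t}$, and refine the cover as $t$ increases from near $0$ to near $d$. Put
\[
s(t)=\min(t,d-t), \qquad C_3=2^{d+11}d^3.
\]

\subsection{One refinement}

The first paragraph of the next proof is Rydin Myerson's repulsion argument \cite[\S 3]{RM1}.

\begin{proposition} \label{prop:step}
Fix $0<t<d$, and put $s=s(t)$ and $t'=t+s/(4d)$. The intersection of $E$ with any cube of side $P^{-t}$ can be covered by $O\big(P^{(t'-t)J(C_3\rho/s)}\big)$ cubes of side $P^{-t'}$.
\end{proposition}

\begin{proof}
We may assume that $P$ is large. Let $\alpha$ and $\alpha+\beta$ lie in the intersection, so that $|\beta|_\infty \le P^{-t}$. As in \S\ref{ss:weyl}, write $S(\alpha)=\sum_v e(\alpha \cdot \ul{F}(v))$, where $v$ runs over the integer points of a box and $\ul{F}$ has leading forms $\ul{f}$. Then
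\[
S(\alpha+\beta)\ol{S(\alpha)}=\sum_z \sum_v e\big((\alpha+\beta) \cdot \ul{F}(v)-\alpha \cdot \ul{F}(v+z)\big).
\]
There are $O(P^n)$ values of $z$, so one of the inner sums is $\gg P^{n-2\rho}$. It runs over a box with sides at most $P$, and the degree $d$ part of its phase is $\beta \cdot \ul{f}$. Apply Lemma~\ref{lem:weyl} with $\eta=\rho$ and $X=P^{2s/(2d-1)}$; note that $X \le P$ because $s \le d/2$. We obtain $\gg X^NP^{-(2^d+1)\rho}$ integer points $x$ with $|x|_\infty \le X$ and $\|m_\beta(x)\| \le X^{d-1}P^{-d}$. At these points $m_\beta(x) \ll P^{-t}X^{d-1}=o(1)$, so in fact
\[
|m_\beta(x)|_\infty \le X^{d-1}P^{-d}.
\]

Put $\beta^*=P^t\beta \in [-1,1]^r$ and $\eps=P^{-s/(4d)}$. If $y \in [-1,1]^N$ satisfies $|y-x/X|_\infty \le 1/X$ for one of our points $x$, then
\[
m_{\beta^*}(y) \ll P^{t-d}+X^{-1}=o(\eps^4).
\]
The set of such $y$ has volume $\gg P^{-(2^d+1)\rho}$, and so at least $P^{-2^{d+1}\rho}$. Therefore $\beta^* \in Y(\eps,\kappa)$, with $\kappa=2^{d+3}d\rho/s$.

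Keeping $\alpha$ fixed, we conclude that the intersection lies in $\alpha+P^{-t}Y(\eps,\kappa)$. Since $\eps=P^{t-t'}$ and $256d^2\kappa=C_3\rho/s$, the result follows from Proposition~\ref{prop:cover}.
\end{proof}

\subsection{Completion of proof}

Put $\tau=\min(\rho/(8r),1/2)$. Define $t_0=\tau$ and $t_{i+1}=t_i+s(t_i)/(4d)$. This sequence increases to $d$. Let $m$ be the first index with $t_m \ge d-\tau$; it does not depend on $P$.

Cover $[0,1]^r$ by $O(P^{r\tau})$ cubes of side $P^{-t_0}$, and apply Proposition~\ref{prop:step} with $t=t_0, \ldots, t_{m-1}$. This covers $E$ by $O(P^{r\tau+G})$ cubes of side $P^{-t_m}$, where
\[
G=\sum_{i=0}^{m-1} (t_{i+1}-t_i)\, J\big(C_3\rho/s(t_i)\big).
\]
For $t_i \le t \le t_{i+1}$ we have $s(t) \le 2s(t_i)$. Since $J$ is non-decreasing,
\[
G \le \int_0^d J\big(2C_3\rho/s(t)\big)\, dt.
\]
The index $j$ is counted by the integrand only when $s(t) \le 2C_3\rho/\Brk_j(\ul{f})$. The set of such $t$ has length at most $4C_3\rho/\Brk_j(\ul{f})$. By \eqref{eq:harmonic},
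\[
G \le 4C_3\rho \sum_{j=1}^r \frac{1}{\Brk_j(\ul{f})} \le \frac{\rho}{4}.
\]
Each cube in the final cover has volume at most $P^{-dr+r\tau}$. So the measure of $E$ is
\[
\ll P^{-dr+2r\tau+\rho/4} \le P^{-dr+\rho/2}.
\]
This proves Proposition~\ref{prop:key}. \qed

\end{document}
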